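\documentclass[11pt,letterpaper]{article}

\usepackage{amsmath, amssymb, amsthm}
\usepackage[margin=1.0in]{geometry}
\usepackage{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand\pa{\partial}
\newcommand\loc{{\textup{loc}}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\sech}{sech}
\newcommand\mx[1]{#1_{\textup{max}}}
\newcommand\mn[1]{#1_{\textup{min}}}
\newcommand{\Bc}{B_{\textup{cr}}}
\newcommand{\Bt}{B_{\textup{tr}}}

\title{Bound on the slope of internal waves\\ and existence of gravity currents}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
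  We study the angle $\theta$ between the horizontal and the interface
  of a steady two-dimensional wave in a channel filled with two ideal
  fluids. Computations show that some of these waves overturn, and the
  global existence theories have left open whether bores and solitary
  waves of depression do so. We prove that they do not. In fact
  $\theta<60^\circ$ for every monotone wave in which the lower fluid
  has the larger dynamic pressure at the crest, and this constant is
  optimal. It follows that the bores of depression of Chen, Walsh and
  Wheeler continue until the interface reaches the lid, where they
  converge to a gravity current. We show that there is exactly one
  monotone current for each admissible depth. In particular,
  Benjamin's half-depth current exists, and it meets the lid at the
  angle of $60^\circ$ predicted by von K\'arm\'an.
\end{abstract}

\section{Introduction}\label{sec:intro}

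In 1940 von K\'arm\'an \cite{karman} adapted Stokes's argument for the
highest wave to a \emph{gravity current}. This is a wedge of fluid, at
rest relative to its own front, which advances along a wall into a
second fluid. He predicted that the interface meets the wall at exactly
$60^\circ$. Benjamin \cite{benjamin} later found that in a horizontal
channel a current with such a front, if it loses no energy, must fill
exactly half of the depth, and he computed an approximation to its
shape. Both arguments take the existence of the flow for granted, and
we know of no earlier proof of it.

Numerically, gravity currents appear as limits of \emph{internal
bores}, which are smooth steady fronts between two layers of fluid
\cite{dvb}. The obstacle to proving this has been the lack of a bound
on the inclination $\theta$ of the interface. For surface waves such
bounds are available. Amick \cite{amick} obtained $31.15^\circ$ without
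vorticity, and Strauss and Wheeler \cite{sw} obtained $45^\circ$ for a
class of waves with favorable vorticity; see also \cite{so}. Internal
waves, by contrast, are seen in computations to overhang \cite{ms,pg},
and the rigorous global theories end in an alternative. Amick and
Turner \cite{at} showed that their solitary waves either broaden into a
bore or develop vertical tangents. Chen, Walsh and Wheeler
\cite{cww:fronts} constructed a curve of bores of elevation and a curve
of bores of depression. In \cite{cww:extreme} they proved that the
first curve overturns in the limit, and that the second either
overturns or tends to a gravity current, whose contact angle they
determined. Which of the two happens was left open.

The purpose of this paper is to settle that question. We use the
subscript $1$ for the lower layer and $2$ for the upper one. Their
densities are $\rho_1>\rho_2>0$, their speeds in a frame moving with
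the wave are $q_1$ and $q_2$, and the channel has height $1$. A wave is
called monotone if its interface descends all the way from crest to
trough. The crest or the trough may be at infinity, and the interface
is allowed to overhang. Here is an informal summary of what we prove.

\begin{theorem}\label{thm:intro}\hfill
  \begin{enumerate}[label=\textup{(\alph*)}]
  \item Consider a monotone bore, or a symmetric monotone wave that is
    periodic or solitary. If $\rho_1q_1^2\ge\rho_2q_2^2$ at the crest,
    then $\theta<60^\circ$. This applies to all monotone bores and
    solitary waves of depression that advance into still fluid. No
    smaller constant is valid for all densities.
  \item Let $h_*=\sqrt{\rho_1}/(\sqrt{\rho_1}+\sqrt{\rho_2})$. Along
    the curve of bores of depression of \cite{cww:fronts}, the upstream
    depth of the lower layer takes every value in $(h_*,1)$. As this
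    depth tends to $1$, the bores converge to a gravity current beneath
    which the stream has depth $h_*$.
  \item For each depth $h\in[\frac12,1)$ there is exactly one monotone
    gravity current. It leaves the lid at $60^\circ$ if $h=\frac12$,
    and tangentially if $h>\frac12$.
  \end{enumerate}
\end{theorem}

For an individual wave our bound is usually smaller than $60^\circ$;
see Theorem~\ref{thm:main} and Corollaries~\ref{cor:bore} and
\ref{cor:solitary}.

Our argument resembles in part that of Strauss and Wheeler \cite{sw}.
They go to the point of the free surface where the quotient $u_x/u$ is
smallest, $u$ being the relative horizontal velocity. At that point the
Hopf lemma and two tangential derivatives of the dynamic boundary
condition combine to give an inequality that contains no derivatives.
Along the way, several terms are discarded because the vorticity gives
them a favorable sign.

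With two fluids the dynamic condition is a single relation between two
velocity fields, so differentiating it twice no longer determines the
normal derivative that the Hopf lemma calls for. We work instead
with $\theta$ itself, which the two layers share on the
interface. One tangential derivative gives
\begin{align*}
  \rho_1q_1^2\,\frac{\pa\theta_1}{\pa n}
  -\rho_2q_2^2\,\frac{\pa\theta_2}{\pa n}
  =g(\rho_1-\rho_2)\sin\theta,
\end{align*}
where $n$ points into the upper layer. At the steepest point both terms
on the left are positive by the Hopf lemma. Thus the upper fluid enters
with a favorable sign, much as the vorticity does in \cite{sw}. Signs
alone do not finish the proof, however. The new ingredient is a sharp
quantitative Hopf lemma, which bounds $\pa\theta_1/\pa n$ from below
using only the largest angle and the depth of the steepest point below
the crest. The extremal case is the flow in a corner, and this is how
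von K\'arm\'an's angle arises. In contrast to \cite{sw}, the bound
needs no continuation argument.

Section~\ref{sec:slope} contains the bound on the slope. In
Section~\ref{sec:existence} we apply it to bores, and we prove the
existence and uniqueness of gravity currents. Solitary and periodic
waves are discussed in Section~\ref{sec:solitary}. In
Section~\ref{sec:contact} we find the angle of contact and deduce that
$60^\circ$ is optimal. On the assumption that the bores do not
overturn, the passage to a gravity current and the contact angle were
first treated in \cite{cww:extreme}. We give independent proofs,
because the $60^\circ$ bound makes them short. Monotonicity is a
hypothesis throughout, and we claim nothing about waves that lack it.

\section{Bound on the slope}\label{sec:slope}

We write $z=x+iy$, and we only look at the part of a wave between a
crest and the next trough. So fix $-\infty\le x_-<x_+\le\infty$. Let
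$S$ be a simple $C^2$ curve which crosses $(x_-,x_+)\times(0,1)$ from
left to right at a positive distance from the two walls. It divides
this region into a lower part $\Omega_1$ and an upper part $\Omega_2$.
Let $s$ be arclength along $S$ and $(u_j,v_j)$ the velocity in
$\Omega_j$. A steady irrotational wave is a solution of
\begin{subequations}\label{eqn:ww}
  \begin{alignat}{2}
    \label{eqn:ww:hol}
    W_j:=u_j-iv_j=q_je^{i\theta_j}&\ \textup{ is holomorphic}
    &\quad&\textup{in }\Omega_j,\\
    \label{eqn:ww:wall}
    \theta_j&=0&\quad&\textup{on }\pa\Omega_j\setminus S,\\
    \label{eqn:ww:kin}
    \theta_1=\theta_2=\theta,\qquad dz/ds&=e^{-i\theta}
    &\quad&\textup{on }S,\\
    \label{eqn:ww:dyn}
    \rho_1q_1^2-\rho_2q_2^2+2Gy&=R&\quad&\textup{on }S.
  \end{alignat}
\end{subequations}
Here $R$ is a constant and $G=g(\rho_1-\rho_2)$. In fact we allow
$\rho_1,\rho_2,G$ to be arbitrary positive numbers, so that the
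Boussinesq model $\rho_1=\rho_2$ is included. We assume that $\log q_j$
and $\theta_j$ belong to $C^1(\overline{\Omega_j})$. A finite end
$x=x_\pm$ should be thought of as a line of symmetry. At an infinite
end we require that $S$ tend to a constant height, and that, uniformly
in $y$, $\theta_j$ tend to zero and $q_j$ to a positive constant.

\begin{definition}[Monotone waves]
  A solution of \eqref{eqn:ww} with these properties is a
  \emph{monotone wave} if
  \begin{align}\label{eqn:mono}
    0\le\theta<\pi\ \textup{ on }S,\qquad\theta\not\equiv0.
  \end{align}
\end{definition}

Angles larger than $\pi/2$ are permitted by \eqref{eqn:mono}, so $S$
need not be a graph. The left end of $S$ is the crest, at height
$\mx\eta$, and the right end is the trough, at height $\mn\eta$. We set
\begin{align*}
  d=\mx\eta-\mn\eta,\qquad \Bc=R-2G\mx\eta,\qquad \Bt=R-2G\mn\eta.
\end{align*}
Thus $\Bc$ and $\Bt$ are the values of $\rho_1q_1^2-\rho_2q_2^2$ at the
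crest and at the trough. Since $\theta$ vanishes at both ends of $S$,
it attains its maximum $\mx\theta\in(0,\pi)$ at some point
$z_0=x_0+iy_0$ of $S$, and $\mn\eta<y_0<\mx\eta$. By the maximum
principle $0\le\theta_j\le\mx\theta$ in $\Omega_j$. Hence a bound on
$\mx\theta$ controls every streamline.

\begin{theorem}\label{thm:main}
  Every monotone wave satisfies
  \begin{align}\label{eqn:main}
    \frac{\mx\theta}{\pi-\mx\theta}
    \left(\frac{\rho_1q_1^2}{\mx\eta-y_0}
    +\frac{\rho_2q_2^2}{y_0-\mn\eta}\right)<G
    \qquad\textup{at }z_0.
  \end{align}
  If $B:=\max(\Bc,-\Bt)\ge0$, then
  \begin{align}\label{eqn:sixty}
    \mx\theta<\frac{\pi Gd}{B+3Gd}\le\frac\pi3.
  \end{align}
\end{theorem}

We prepare the proof with two lemmas. The first is an application of
the bathtub principle \cite{ll}.

\begin{lemma}\label{lem:bathtub}
  Let $0<\beta<1$ and $0<a<\infty$, and let
  $\delta\colon(0,\infty)\to[0,\pi\beta]$ have integral $\pi\beta a$.
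  Define
  \begin{align}\label{eqn:K}
    K(\zeta)=\zeta^{-\beta}\exp\Big(-\frac1\pi\int_0^\infty
    \frac{\delta(t)}{t+\zeta}\,dt\Big),
    \qquad\zeta\in\C\setminus(-\infty,0].
  \end{align}
  Then
  \begin{align*}
    -\int_0^\infty K'(r)\,r^{\beta-1}\,dr\ge\frac1a.
  \end{align*}
\end{lemma}

\begin{proof}
  If $\phi$ is positive and decreasing, then
  $\int_0^\infty\delta\phi\,dt\le\pi\beta\int_0^a\phi\,dt$. Indeed,
  $(\delta-\pi\beta\mathbf 1_{(0,a)})(\phi-\phi(a))\le0$ pointwise, and
  the first factor has integral zero. We fix $r>0$ and take first
  $\phi=(t+r)^{-1}$ and then $\phi=(t+r)^{-2}$. This gives
  \begin{align*}
    K(r)\ge r^{-\beta}\Big(\frac r{r+a}\Big)^{\beta}=(r+a)^{-\beta},
    \qquad
    -\frac{K'(r)}{K(r)}
    =\frac\beta r-\frac1\pi\int_0^\infty\frac{\delta(t)\,dt}{(t+r)^2}
    \ge\frac\beta{r+a}.
  \end{align*}
  Therefore $-K'(r)r^{\beta-1}\ge\beta r^{\beta-1}(r+a)^{-\beta-1}$.
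  The right side is the derivative of $a^{-1}(r/(r+a))^\beta$, so its
  integral is $1/a$.
\end{proof}

The second lemma is the heart of the paper. It is purely kinematic, in
the sense that \eqref{eqn:ww:dyn} plays no part in it.

\begin{lemma}[Quantitative Hopf lemma]\label{lem:hopf}
  At the steepest point $z_0$ of a monotone wave,
  \begin{align}\label{eqn:hopf}
    \frac1{q_1}\frac{dq_1}{ds}
    >\frac{\mx\theta}{\pi-\mx\theta}\,\frac{\sin\mx\theta}{\mx\eta-y_0},
    \qquad
    -\frac1{q_2}\frac{dq_2}{ds}
    >\frac{\mx\theta}{\pi-\mx\theta}\,\frac{\sin\mx\theta}{y_0-\mn\eta}.
  \end{align}
\end{lemma}

\begin{proof}
  The rotation $z\mapsto i-z$, with new velocities $W_j(i-z)$,
  preserves \eqref{eqn:ww:hol}--\eqref{eqn:ww:kin}. It exchanges the
  two layers, exchanges crest and trough, and reverses $s$. So it is
  enough to prove the first inequality. We drop the subscript $1$ and
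  put $\beta=\mx\theta/\pi$, $q_0=q(z_0)$ and $q_0'=(dq/ds)(z_0)$.

  \emph{Step 1: passage to a half-plane.} Let $w$ be the complex
  potential, so that $dw/dz=W$. We have $dw=q\,ds$ on $S$, $dw=q\,dx$
  on the bed, and $dw=iq\,dy$ on a finite end. Hence $w$ maps
  $\Omega_1$ conformally onto a rectangle, a half-strip or a strip,
  with $S$ going to the top side. We map the upper half-plane $\HH$
  onto this region in such a way that $\zeta=\infty$ corresponds to
  $z_0$ and $\zeta=0$ to the trough. By the Schwarz--Christoffel
  formula,
  \begin{align*}
    \frac{dw}{d\zeta}=-C\prod_{l=1}^4(\zeta+t_l)^{-1/2},
    \qquad C>0,\qquad 0=t_1\le t_2<t_3\le t_4=:b.
  \end{align*}
  Here $t_1=t_2$ if $x_+=\infty$, and $t_3=t_4$ if $x_-=-\infty$. The
  ray $(-\infty,-b)$ corresponds to the part of $S$ between $z_0$ and
  the crest, the interval $[-b,0]$ to the bed and the ends, and
  $(0,\infty)$ to the rest of $S$. We note that
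  \begin{align}\label{eqn:sc}
    w-w(z_0)=\frac C\zeta+O(|\zeta|^{-2})
    \ \textup{ as }\zeta\to\infty,
    \qquad
    \Big|\frac{dw}{d\zeta}(-t)\Big|>\frac C{t^2}
    \ \textup{ for }t>b.
  \end{align}

  From now on $\log W=\log q+i\theta$ is regarded as a function of
  $\zeta$. It is continuous on $\overline\HH\cup\{\infty\}$. The
  harmonic function $\alpha=\mx\theta-\theta$ takes values in
  $[0,\pi\beta]$, and it equals $\pi\beta$ on $[-b,0]$. Because
  $d\theta/ds=0$ at $z_0$, the derivative of $\log W$ with respect to
  $w$ at that point is $q_0'/q_0^2$. So \eqref{eqn:sc} gives
  $r\alpha(ir)\to Cq_0'/q_0^2$ as $r\to\infty$. By Poisson's formula
  and monotone convergence, this means that
  \begin{align}\label{eqn:mass}
    \frac1\pi\int_\R\alpha(\xi)\,d\xi=\frac{Cq_0'}{q_0^2}.
  \end{align}
  In particular $\alpha$ is integrable on $\R$ and $q_0'>0$.

  \emph{Step 2: factoring the velocity.} Let $\delta(t)=\alpha(-t)$ for
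  $t>0$, and define $a$ and $K$ as in Lemma~\ref{lem:bathtub}. Then
  \begin{align}\label{eqn:factor}
    \frac{W(z_0)}{W}
    =\exp\Big(\frac1\pi\int_\R\frac{\alpha(\xi)\,d\xi}{\xi-\zeta}\Big)
    =\zeta^\beta K(\zeta)E(\zeta),
    \qquad
    E(\zeta):=\exp\Big(\frac1\pi\int_0^\infty
    \frac{\alpha(\xi)\,d\xi}{\xi-\zeta}\Big).
  \end{align}
  The first equality holds in $\HH$ because the logarithms of both
  sides have imaginary part $\alpha$ and vanish at $i\infty$. On the
  negative real axis $E$ is holomorphic and real, and $E\ge1$ there.

  Since $\delta=\pi\beta$ on $(0,b)$, we can rewrite \eqref{eqn:K} as
  \begin{align*}
    K(\zeta)=(\zeta+b)^{-\beta}
    \exp\Big(-\frac1\pi\int_b^\infty\frac{\delta(t)}{t+\zeta}\,dt\Big).
  \end{align*}
  Thus $K$ is holomorphic off $(-\infty,-b]$ and real on $(-b,\infty)$.
  By \eqref{eqn:factor} it is continuous up to either side of the cut,
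  and
  \begin{align}\label{eqn:k}
    k(t):=-\frac1\pi\im K(-t+i0)
    =\frac{q_0\,t^{-\beta}}{\pi E(-t)}\,\frac{\sin\theta(-t)}{q(-t)}\ge0
    \qquad\textup{for }t>b.
  \end{align}
  Moreover $K=O(|\zeta|^{-\beta})$ at infinity. For $\re\zeta\ge0$ this
  follows from \eqref{eqn:K}, and for $\re\zeta\le0$ it follows from
  \eqref{eqn:factor}, where $E\to1$. Cauchy's formula therefore gives
  \begin{align*}
    K(r)=\int_b^\infty\frac{k(t)}{t+r}\,dt\qquad\textup{for }r>0.
  \end{align*}
  We differentiate in $r$ and use the beta integral
  \begin{align*}
    \int_0^\infty\frac{r^{\beta-1}}{(t+r)^2}\,dr
    =\frac{\pi(1-\beta)}{\sin\pi\beta}\,t^{\beta-2}.
  \end{align*}
  Tonelli's theorem and Lemma~\ref{lem:bathtub} then yield
  \begin{align}\label{eqn:moment}
    \pi\int_b^\infty k(t)\,t^{\beta-2}\,dt
    =-\frac{\sin\pi\beta}{1-\beta}\int_0^\infty K'(r)\,r^{\beta-1}\,dr
    \ge\frac{\sin\pi\beta}{(1-\beta)a}.
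  \end{align}

  \emph{Step 3: the height of the crest.} Along $S$ we have
  $dy=-\sin\theta\,ds$ and $ds=|dw|/q$. By \eqref{eqn:sc},
  \eqref{eqn:k}, the inequality $E\ge1$ and \eqref{eqn:moment},
  \begin{align*}
    \mx\eta-y_0
    =\int_b^\infty\frac{\sin\theta(-t)}{q(-t)}
    \Big|\frac{dw}{d\zeta}(-t)\Big|\,dt
    >\frac{\pi C}{q_0}\int_b^\infty k(t)\,t^{\beta-2}\,dt
    \ge\frac{C\sin\pi\beta}{q_0(1-\beta)a}.
  \end{align*}
  Finally, $\beta a\le Cq_0'/q_0^2$ by \eqref{eqn:mass}. Hence
  \begin{align*}
    \mx\eta-y_0>\frac{\beta\sin\pi\beta}{1-\beta}\,\frac{q_0}{q_0'},
  \end{align*}
  which is the first inequality in \eqref{eqn:hopf}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
  The derivative of \eqref{eqn:ww:dyn} along $S$ is
  \begin{align*}
    \rho_1q_1\frac{dq_1}{ds}-\rho_2q_2\frac{dq_2}{ds}=G\sin\theta.
  \end{align*}
  We evaluate it at $z_0$, insert \eqref{eqn:hopf}, and divide by
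  $\sin\mx\theta>0$. The result is \eqref{eqn:main}.

  Next, \eqref{eqn:ww:dyn} shows that at $z_0$
  \begin{align*}
    \rho_1q_1^2\ge\Bc+2G(\mx\eta-y_0),\qquad
    \rho_2q_2^2\ge-\Bt+2G(y_0-\mn\eta).
  \end{align*}
  If $B\ge0$, one of the two terms in parentheses in \eqref{eqn:main}
  is therefore at least $B/d+2G$. So
  $\mx\theta(B/d+2G)<G(\pi-\mx\theta)$, and this is \eqref{eqn:sixty}.
\end{proof}

\section{Existence of gravity currents}\label{sec:existence}

By a \emph{bore} we now mean a monotone wave with $x_\pm=\pm\infty$. We
write $h_-=\mx\eta$ and $h_+=\mn\eta$ for the depths of the lower layer
at its two ends. After multiplying $W_j$ by $\sqrt{\rho_j/G}$, we may
and do assume that the dynamic condition reads
\begin{align}\label{eqn:dyn}
  q_1^2-q_2^2=R-2y\qquad\textup{on }S.
\end{align}
Let $m_1$ and $m_2$ be the fluxes of these rescaled velocities through
the two layers. We recall the classical conjugate flow relations.

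\begin{lemma}\label{lem:conjugate}
  Every bore satisfies
  \begin{align*}
    m_1=h_-h_+,\qquad m_2=(1-h_-)(1-h_+),\qquad R=2h_-+2h_+-1.
  \end{align*}
\end{lemma}

\begin{proof}
  The imaginary part of $W_j^2\,dz$ vanishes on the walls and equals
  $q_j^2\sin\theta\,ds$ on $S$. So Cauchy's theorem gives
  \begin{align*}
    \frac{m_1^2}{h_+}-\frac{m_1^2}{h_-}=\int_Sq_1^2\sin\theta\,ds,
    \qquad
    \frac{m_2^2}{1-h_-}-\frac{m_2^2}{1-h_+}=\int_Sq_2^2\sin\theta\,ds.
  \end{align*}
  We subtract and use \eqref{eqn:dyn}. It follows that the function
  $e(y)=m_1^2/y+m_2^2/(1-y)+Ry-y^2$ has the same value at $h_-$ and
  $h_+$. Also $e'(h_\pm)=0$, by \eqref{eqn:dyn} at the two ends. Hence
  the monic quartic $y(1-y)(e(y)-e(h_+))$ equals $(y-h_-)^2(y-h_+)^2$.
  Now compare the values at $y=0$, the values at $y=1$, and the
  coefficients of $y^3$.
\end{proof}

In particular $\Bc=2h_+-1$ and $\Bt=2h_--1$, so that
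Theorem~\ref{thm:main} takes a geometric form.

\begin{corollary}\label{cor:bore}
  A bore whose interface does not cross the middle of the channel has
  $\mx\theta<\pi/3$. If $h_+\ge\frac12$, then
  \begin{align*}
    \mx\theta<\pi\,\frac{h_--h_+}{3h_--h_+-1}.
  \end{align*}
\end{corollary}

Consider a bore of depression that advances into still fluid. Before
rescaling, its two layers have equal speeds at the crest $x=-\infty$.
After rescaling, these speeds are $h_+$ and $1-h_+$ by
Lemma~\ref{lem:conjugate}. Therefore
\begin{align*}
  h_+=h_*=\frac{\sqrt{\rho_1}}{\sqrt{\rho_1}+\sqrt{\rho_2}},
\end{align*}
and the corollary applies whenever $\rho_1\ge\rho_2$. The only
existence result that we use is the following one.

\medskip\noindent\textbf{Theorem} (Chen, Walsh and Wheeler
\cite{cww:fronts}; see also \cite{cww:note})\textbf{.}
\emph{Let $\rho_1>\rho_2>0$. There is a continuous curve of bores,
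parametrized by $\tau\in(0,\infty)$, whose interfaces are strictly
decreasing graphs $y=\eta(x;\tau)$ with $h_+=h_*$. As $\tau\to0$ we
have $h_-(\tau)\to h_*$. As $\tau\to\infty$, either
$\limsup\|\eta_x(\cdot\,;\tau)\|_{L^\infty}=\infty$ or
$\limsup h_-(\tau)=1$.}
\medskip

If $h_-\to1$ and $h_+\to h$, then Lemma~\ref{lem:conjugate} gives
$m_1\to h$, $m_2\to0$ and $R\to1+2h$. This leads to the following
problem for a single moving fluid.

\begin{definition}[Gravity currents]\label{def:current}
  Let $0<h<1$. A \emph{gravity current of depth $h$} is a pair
  $(\eta,\psi)$ with the following properties. The function $\eta$ is
  Lipschitz and nonincreasing. It equals $1$ for $x\le0$, it is smooth
  and less than $1$ for $x>0$, and it tends to $h$ as $x\to\infty$. The
  function $\psi$ is bounded and harmonic in
  $\Omega=\{0<y<\eta(x)\}$ and continuous on $\overline\Omega$. It
  equals $0$ on $y=0$ and $h$ on $y=\eta(x)$, and
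  \begin{align}\label{eqn:Q}
    |\nabla\psi|=Q(y):=\sqrt{1+2h-2y}
    \qquad\textup{on }y=\eta(x),\ x>0.
  \end{align}
\end{definition}

Letting $x\to0$ in \eqref{eqn:Q}, we see that necessarily
$h\ge\frac12$. The case $h=\frac12$ is Benjamin's flow, with speed
$\frac12$ upstream and speed $1$ downstream.

\begin{theorem}\label{thm:current}\hfill
  \begin{enumerate}[label=\textup{(\alph*)}]
  \item\label{thm:current:exist} For every $h\in[\frac12,1)$ there is
    exactly one gravity current of depth $h$. Its inclination is at
    most $\pi(1-h)/(2-h)$.
  \item\label{thm:current:limit} Consider any sequence of bores with
    $h_+\ge\frac12$, $h_+\to h<1$ and $h_-\to1$. After horizontal
    translations, their interfaces converge uniformly to that of the
    current of depth $h$. Below the limiting interface their velocities
    converge locally uniformly to that of the current, and above it
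    they converge locally uniformly to zero.
  \item\label{thm:current:curve} The bores on the curve of Chen, Walsh
    and Wheeler satisfy $|\eta_x|<\sqrt3$, and $h_-$ takes every value
    in $(h_*,1)$ along this curve.
  \end{enumerate}
\end{theorem}

The proof rests on a compactness lemma and a uniqueness lemma. Both use
the level $y_*=(1+2h)/3$, which lies in $(h,1)$, and the elementary
facts that
\begin{align}\label{eqn:yQ}
  yQ(y)\textup{ is strictly increasing on }[0,y_*],\qquad hQ(h)=h.
\end{align}
Standard results on boundary values of holomorphic functions can be
found in \cite{duren}.

\begin{lemma}[Compactness]\label{lem:compact}
  Take a sequence of bores as in
  Theorem~\ref{thm:current}\ref{thm:current:limit}, translated so that
  their interfaces pass through $(0,y_*)$. A subsequence converges, in
  the sense stated there, to a translate of a gravity current of depth
  $h$ whose free surface is strictly decreasing.
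\end{lemma}

\begin{proof}
  \emph{Step 1: the lower fluid.} Let
  $\Sigma=\{w=\xi+i\sigma:0<\sigma<1\}$. For the $n$th bore, divide the
  complex potential of the lower layer by $m_1$, and let
  $z_n\colon\Sigma\to\Omega_1$ be the inverse map, normalized by
  $z_n(i)=iy_*$. Thus $z_n'=m_1/W_1$. Reflection extends $z_n$ to
  $|\sigma|<1$, where $|\arg z_n'|\le\pi/3$ by
  Corollary~\ref{cor:bore}. The maximum principle gives
  $\sigma/2\le\im z_n\le\sigma$ in $\Sigma$, and so
  $\frac12\le z_n'\le1$ on the real axis.

  The two functions $(z_n')^{\pm5/4}$ have arguments between
  $\pm5\pi/12$. Hence their moduli are comparable to their real parts,
  which are positive harmonic functions bounded on the real axis. By
  Harnack's inequality and Poisson's formula,
  \begin{align}\label{eqn:hardy}
    |z_n'(\xi+i\sigma)|^{\pm5/4}\le\frac M{1-\sigma},
    \qquad
    \int_{\xi_0}^{\xi_0+1}|z_n'(\xi+i\sigma)|^{\pm5/4}\,d\xi\le M
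  \end{align}
  for $0\le\sigma\le1$ and all $\xi_0$, with an absolute constant $M$.
  The first bound makes the $z_n$ uniformly H\"older continuous on
  bounded subsets of $\overline\Sigma$. So a subsequence converges
  locally uniformly on $\overline\Sigma$ to a map $z$.

  The limit satisfies \eqref{eqn:hardy} for $\sigma<1$. Consequently
  $z'$, $1/z'$ and
  \begin{align*}
    f=\log q+i\theta:=\log(h/z')
  \end{align*}
  have boundary values on $\sigma=\pm1$, almost everywhere and in
  $L^1_\loc$, and they are the Poisson integrals of these values. The
  curve $\xi\mapsto z(\xi+i)$ is locally absolutely continuous with
  derivative $z'$. Since $0\le\theta\le\pi/3$, and since $1/z'$ obeys
  \eqref{eqn:hardy}, this curve is the graph of a nonincreasing
  Lipschitz function $\eta\colon\R\to[h,1]$. The interfaces converge to
  $\eta$ locally uniformly, and $z$ maps $\Sigma$ conformally onto
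  $\Omega=\{0<y<\eta(x)\}$. We define $\psi$ on $\Omega$ by
  $\psi(z(w))=h\sigma$. Lastly, the functions $\log(m_1/z_n')$ are
  bounded in $L^2$ of every unit interval of $\sigma=1$. Any weak limit
  has Poisson integral $f$, so they converge to $f$ weakly in
  $L^2_\loc$ on that line.

  \emph{Step 2: the upper fluid.} Let $\chi$ be the stream function of
  the upper layer of the $n$th bore. It vanishes on $S$, and
  $0\le\chi\le m_2$, where $m_2\to0$. In particular $\nabla\chi\to0$
  locally uniformly in $\{\eta(x)<y<1\}$. For a smooth function $\phi$
  with compact support in the open channel, we have
  \begin{align*}
    \iint_{\Omega_2}\phi^2q_2^2\le4m_2^2\iint|\nabla\phi|^2,
    \qquad
    \int_S\phi\,q_2^2\,dx\le\iint_{\Omega_2}|\nabla\phi|\,q_2^2.
  \end{align*}
  The first inequality comes from multiplying $\Delta\chi=0$ by
  $\phi^2\chi$. For the second, note that the field
  $(2\chi_x\chi_y,\chi_y^2-\chi_x^2)$ is divergence free, has length
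  $q_2^2$, and has upward flux $q_2^2\,dx$ through $S$. It follows that
  $\int q_2^2\,dx\to0$ over the part of $S$ that lies in any fixed
  compact subset of the open channel.

  \emph{Step 3: the dynamic condition.} Write $y(\xi)=\im z(\xi+i)$,
  and let $J$ be a compact interval on which $y(\xi)<1$. For large $n$
  the arcs $z_n(J+i)$ lie in a fixed compact subset of the open
  channel. On that set $Q_n=\sqrt{R-2y}$, with $R$ the constant of the
  $n$th bore, converges uniformly to $Q>0$. By \eqref{eqn:dyn},
  \begin{align*}
    0\le q_1\log\frac{q_1}{Q_n}\le\frac{q_1(q_1-Q_n)}{Q_n}
    \le\frac{q_2^2}{Q_n}
  \end{align*}
  on these arcs. Since $m_1\,d\xi=q_1\,ds\le2q_1\,dx$, Step~2 shows
  that $\log(q_1/Q_n)\to0$ in $L^1(J)$. By the weak convergence in
  Step~1, $q=Q(y(\xi))$ almost everywhere on $J$.

  Thus $\re f$ is H\"older continuous on $J$. By Privalov's theorem $f$
  is locally H\"older continuous up to the interior of $J$, and so
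  $y(\xi)$ gains a derivative. Repeating the argument, we find that $f$
  is smooth up to the part of the boundary where $y<1$, and that
  \eqref{eqn:Q} holds there. Because $dy/d\xi=-h\sin\theta/q$, the
  Cauchy--Riemann equations give
  \begin{align}\label{eqn:nekrasov}
    \frac{\pa\theta}{\pa\sigma}=\frac{\pa\log q}{\pa\xi}
    =\frac{h\sin\theta}{q^3}\qquad\textup{where }\sigma=1,\ y<1.
  \end{align}

  \emph{Step 4: the two ends.} Let $y_\pm=\eta(\pm\infty)$, so that
  $y_+\le y_*\le y_-$. As $\xi_0\to\pm\infty$ we have
  $\im z(w+\xi_0)\to y_\pm\sigma$, and hence $z'(w+\xi_0)\to y_\pm$
  locally uniformly in $|\sigma|<1$. On the other hand, Poisson's
  formula at a point of the real axis reads
  \begin{align*}
    \log q(\xi_0)=\frac12\int_\R\sech\frac{\pi(\xi-\xi_0)}2\,
    \log q(\xi+i)\,d\xi.
  \end{align*}
  Letting $\xi_0\to\pm\infty$ and using Step~3 and \eqref{eqn:hardy},
  we obtain
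  \begin{align}\label{eqn:ends}
    h/y_+=Q(y_+),\qquad\textup{and}\qquad
    h/y_-=Q(y_-)\ \textup{ if $\eta<1$ everywhere}.
  \end{align}
  The first equality and \eqref{eqn:yQ} give $y_+=h$.

  Next we integrate $1/z'$ around a long rectangle
  $[-N,N]\times[0,1]$ and take imaginary parts. The first bound in
  \eqref{eqn:hardy} justifies passing to the limit on the vertical
  sides. On the top side
  $\im(1/z')=-h^{-2}q^2\,dy/d\xi=-h^{-2}Q^2\,dy/d\xi$ almost
  everywhere, since $dy/d\xi=0$ almost everywhere on the set where
  $y=1$. Therefore
  \begin{align*}
    0=\int_h^{y_-}Q(y)^2\,dy-\frac{h^2}{h}+\frac{h^2}{y_-}
    =\frac{(1-y_-)(y_--h)^2}{y_-}.
  \end{align*}
  As $y_-\ge y_*>h$, we conclude that $y_-=1$. But
  $Q(1)^2=2h-1<h^2$, so by \eqref{eqn:ends} it is impossible that
  $\eta<1$ everywhere. Thus $\eta=1$ precisely on a left half-line, and
  $(\eta,\psi)$ is a translate of a gravity current.

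  The interfaces are monotone and their limits at $\pm\infty$ converge
  to those of $\eta$, so their convergence is uniform. Finally, a zero
  of $\theta$ on the free surface would contradict
  \eqref{eqn:nekrasov} and the Hopf lemma.
\end{proof}

The next proof combines the sliding method \cite{bn} with the
comparison by dilation that is familiar from free streamline theory
\cite{serrin}.

\begin{lemma}[Uniqueness]\label{lem:unique}
  There is at most one gravity current of depth $h$.
\end{lemma}

\begin{proof}
  Let $(\eta,\psi)$ and $(\tilde\eta,\tilde\psi)$ be two of them. For
  $\tau\ge0$ and $\mu\ge1$ put
  \begin{align*}
    \eta_{\tau,\mu}(x)=\mu\,\tilde\eta(x/\mu-\tau),\qquad
    \psi_{\tau,\mu}(x,y)=\tilde\psi(x/\mu-\tau,y/\mu).
  \end{align*}
  Note that $\eta_{\tau,\mu}\ge\mu\eta_{\tau,1}$. Suppose that
  $\eta_{\tau,\mu}\ge\eta$ and $\eta_{\tau,\mu}\not\equiv\eta$. Then
  $\psi_{\tau,\mu}<\psi$ in $\Omega$ by the maximum principle. If the
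  two graphs touch at a height $y<1$, then both are smooth at that
  point, and the Hopf lemma gives $|\nabla\psi|<|\nabla\psi_{\tau,\mu}|$
  there. In other words,
  \begin{align}\label{eqn:touch}
    yQ(y)<(y/\mu)\,Q(y/\mu).
  \end{align}

  Fix $X>0$ with $\eta(X)<y_*$. We claim that if
  $\eta_{\tau,1}\ge\eta$ on $(-\infty,X]$, then the same holds on $\R$.
  Otherwise there is a smallest $\mu>1$ for which
  $\eta_{\tau,\mu}\ge\eta$. The difference $\eta_{\tau,\mu}-\eta$ is at
  least $(\mu-1)h$ on $(-\infty,X]$, and it tends to $(\mu-1)h$ at
  $+\infty$. So it must vanish at some $x>X$, at a height $y<y_*$. Now
  \eqref{eqn:touch} contradicts \eqref{eqn:yQ}, and the claim follows.

  By the claim, $\eta_{X,1}\ge\eta$. Let $\tau_0\in[0,X]$ be the
  smallest $\tau$ for which $\eta_{\tau,1}\ge\eta$, and suppose that
  $\tau_0>0$. Since \eqref{eqn:touch} is false for $\mu=1$, we have
  $\eta_{\tau_0,1}>\eta$ on $[\tau_0/2,X]$. This persists when $\tau_0$
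  is replaced by a slightly smaller $\tau$, while $\eta_{\tau,1}=1$ on
  $(-\infty,\tau_0/2]$. By the claim, $\tau_0$ was not the smallest
  value. Hence $\tau_0=0$, that is, $\tilde\eta\ge\eta$. Exchanging the
  roles of the two currents gives $\tilde\eta=\eta$, and then
  $\tilde\psi=\psi$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:current}]
  On the curve of Chen, Walsh and Wheeler we have $h_+=h_*>\frac12$, so
  $|\eta_x|<\sqrt3$ by Corollary~\ref{cor:bore}. Their first
  alternative is thereby excluded, and $\limsup h_-(\tau)=1$. This
  proves \ref{thm:current:curve}, by continuity.

  As the densities vary, $h_*$ takes every value in $(\frac12,1)$. So
  there is a bore for every pair $\frac12<h_+<h_-<1$. Applying
  Lemma~\ref{lem:compact} to a suitable sequence of these, we obtain a
  gravity current for every $h\in[\frac12,1)$. It is unique by
  Lemma~\ref{lem:unique}, and the bound on its inclination is the limit
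  of the one in Corollary~\ref{cor:bore}. This is
  \ref{thm:current:exist}.

  Exactly one translate of the current passes through $(0,y_*)$. Thus
  all the subsequential limits in Lemma~\ref{lem:compact} coincide,
  which proves \ref{thm:current:limit}.
\end{proof}

The threshold $\frac12$ in Corollary~\ref{cor:bore} cannot be lowered.
The bores of elevation of \cite{cww:fronts}, reflected so that they
descend to the right, have $h_-=h_*$. Rotating them by $180^\circ$
preserves the form of \eqref{eqn:dyn} and produces bores with
$h_+=1-h_*$, which can be any number in $(0,\frac12)$. According to
\cite{cww:extreme}, their slopes are unbounded.

\section{Solitary and periodic waves}\label{sec:solitary}

We return to the original variables of \eqref{eqn:ww}. Consider a
solitary wave of amplitude $d$ that is symmetric about $x=0$ and
monotone on each side, and that travels at speed $c$ into still fluid.
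Then $q_1$ and $q_2$ both tend to $c$ at infinity.

\begin{corollary}\label{cor:solitary}
  If $\rho_1>\rho_2$ and the wave is one of depression, then
  \begin{align*}
    \mx\theta<\frac{\pi gd}{c^2+3gd}<\frac\pi3.
  \end{align*}
  In the Boussinesq model, $\mx\theta<\pi/3$ both for waves of
  depression and for waves of elevation.
\end{corollary}

\begin{proof}
  For a wave of depression take $(x_-,x_+)=(-\infty,0)$. The crest is
  at infinity, so $\Bc=(\rho_1-\rho_2)c^2\ge0$. For a wave of elevation
  with $\rho_1=\rho_2$ take $(x_-,x_+)=(0,\infty)$, so that $\Bt=0$. In
  either case \eqref{eqn:sixty} applies.
\end{proof}

The same bound holds on every streamline. So for waves of depression,
vertical tangents are ruled out of the alternative of Amick and Turner
\cite{at}. What remains is broadening, which is the behavior computed
in \cite{tvb}.

For a periodic wave the signs of $\Bc$ and $\Bt$ are not known in
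advance. In that case it is more natural to read
Theorem~\ref{thm:main} as a necessary condition for steepness.

\begin{corollary}[Steep waves must reverse the dynamic pressures]
  If a monotone wave has $\mx\theta\ge\pi/3$, and in particular if it
  overturns, then $\rho_1q_1^2<\rho_2q_2^2$ at the crest and
  $\rho_1q_1^2>\rho_2q_2^2$ at the trough.
\end{corollary}

\begin{proof}
  Otherwise $B\ge0$, and \eqref{eqn:sixty} gives $\mx\theta<\pi/3$.
\end{proof}

\section{The angle of contact}\label{sec:contact}

The analogous question for the extreme Stokes wave is delicate
\cite{aft}, and nearby smooth waves are steeper than the limiting
corner \cite{mcleod}. For Benjamin's current we already know that
$\theta\le\pi/3$, and this one-sided information leads to a direct
proof.

\begin{theorem}\label{thm:contact}
  Let $\eta$ be the profile of the gravity current of depth $h$. As
  $x\searrow0$,
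  \begin{enumerate}[label=\textup{(\alph*)}]
  \item\label{thm:contact:flat} $\eta'(x)\to0$ if $h>\frac12$;
  \item\label{thm:contact:corner} $\eta'(x)\to-\sqrt3$ if $h=\frac12$.
  \end{enumerate}
\end{theorem}

\begin{proof}
  We use the function $f=\log q+i\theta$ from the proof of
  Lemma~\ref{lem:compact}, with $\xi$ shifted so that the point of
  contact is $w=i$. The map $\zeta=1+e^{\pi w}$ takes $\Sigma$ onto
  $\HH$. The bed and the wetted part of the lid go to the positive real
  axis, where $\theta=0$. The free surface goes to the points
  $\zeta=-t$ with $t=e^{\pi\xi}-1>0$. Recall that $0\le\theta\le\pi/3$.

  \ref{thm:contact:flat} By reflection, $f$ is a holomorphic function
  of $\sqrt\zeta$ in the right half-plane. Its imaginary part is
  bounded, so it is the Poisson integral of its boundary values. On the
  boundary its real part is $\log Q(y(\xi))$, which is H\"older
  continuous near the origin because $Q(1)>0$. By Privalov's theorem
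  $f$ is continuous at the origin. Since $f$ is real on the positive
  axis, $\theta\to0$ there.

  \ref{thm:contact:corner} Now $Q(1)=0$, and integrating
  \eqref{eqn:nekrasov} gives
  \begin{align}\label{eqn:cube}
    q(\xi+i)^3=\frac32\int_0^\xi\sin\theta(\xi'+i)\,d\xi'
    \qquad\textup{for }\xi>0.
  \end{align}
  In what follows $f$ is a function of $\zeta$, $0<r<1$, and $M$
  denotes various constants independent of $r$. By \eqref{eqn:cube},
  $\re f\le\frac13\log r+M$ on the interval $(-2r,-r)$. Let $\omega$ be
  harmonic measure for $\HH$ at the point $ir$. Parseval's identity
  shows that
  \begin{align*}
    \int_\R|f-f(ir)|^2\,d\omega
    =2\int_\R|\theta-\theta(ir)|^2\,d\omega\le M.
  \end{align*}
  The $\omega$-measure of $(-2r,-r)$ is a positive number independent
  of $r$. Hence $\re f(ir)\le\frac13\log r+M$.

  The imaginary part of $f-\frac13\log\zeta$ is bounded. It vanishes on
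  the positive axis and equals $\theta-\pi/3$ on the negative axis. By
  the Schwarz formula,
  \begin{align*}
    \frac1\pi\int_0^\infty\Big(\frac\pi3-\theta(-t)\Big)
    \Big(\frac t{t^2+r^2}-\frac t{t^2+1}\Big)\,dt
    =\re f(ir)-\frac13\log r-\re f(i)\le M.
  \end{align*}
  Thanks to the bound on the slope, the integrand is nonnegative. We
  let $r\to0$, use monotone convergence, and return to the variable
  $\xi$. The result is
  \begin{align}\label{eqn:dini}
    \int_0^1\Big(\frac\pi3-\theta(\xi+i)\Big)\frac{d\xi}\xi<\infty.
  \end{align}

  It follows that the mean of $\pi/3-\theta$ over $(0,\xi)$ tends to
  zero with $\xi$. So by \eqref{eqn:cube}, $q^3/\xi$ is bounded below
  for $0<\xi<1$, and then \eqref{eqn:nekrasov} gives
  $|\pa\theta/\pa\sigma|\le M/\xi$ on the free surface. Rescale the
  half-disk of radius $\xi/2$ about $\xi+i$ to unit size. There
  $\theta$ is a bounded harmonic function with bounded Neumann data, so
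  near the center it satisfies a H\"older estimate independent of
  $\xi$. Thus $\theta(\xi+i)$ is a uniformly continuous function of
  $\log\xi$ for small $\xi$. Together with \eqref{eqn:dini}, this
  forces $\theta(\xi+i)\to\pi/3$ as $\xi\to0$.
\end{proof}

\begin{corollary}
  For every $\varepsilon>0$ there are densities $\rho_1>\rho_2$ and a
  bore of depression, advancing into still fluid, with
  $\mx\theta>\pi/3-\varepsilon$.
\end{corollary}

\begin{proof}
  By Theorem~\ref{thm:current}\ref{thm:current:curve} there is a
  sequence of such bores with $h_+\to\frac12$ and $h_-\to1$. By
  Theorem~\ref{thm:current}\ref{thm:current:limit} their interfaces
  converge uniformly to that of Benjamin's current, whose Lipschitz
  constant is $\sqrt3$ by Theorem~\ref{thm:contact}. Lipschitz
  constants are lower semicontinuous under uniform convergence, so
  $\mx\theta\to\pi/3$ along the sequence.
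\end{proof}

\end{document}
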